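\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\epsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\vN}{\vec N}
\newcommand{\normm}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[Cubic averages along nilpotent polynomials]{Pointwise convergence of cubic averages along nilpotent polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $g_1,\ldots,g_d$ be polynomial sequences in mutually commuting nilpotent groups of measure preserving transformations of $(X,\mu)$. We prove that the average
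\[
\frac1{N_1\cdots N_d}\sum_{n_1=1}^{N_1}\cdots\sum_{n_d=1}^{N_d}\ \prod_{\e\in\{0,1\}^d,\ \e\ne0}f_\e\bigl(g_1(n_1)^{\e_1}\cdots g_d(n_d)^{\e_d}x\bigr)
\]
converges almost everywhere as $\min N_i\to\infty$. The degrees, the nilpotency steps and the system are arbitrary.

We also obtain a pointwise theorem for transformations satisfying no algebraic relation, along additive polynomials in incomparable sets of variables.

Both results come from a pointwise estimate by Host's seminorms. Its proof combines Song's nilpotent circle method with a density increment argument based on global hypercontractivity.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Pointwise convergence for polynomial averages}
Let $(X,\mathcal X,\mu)$ be a probability space and $\Gamma$ a nilpotent group of invertible measure preserving transformations of $X$. A \emph{polynomial sequence} in $\Gamma$ is a map $g(n)=T_1^{p_1(n)}\cdots T_l^{p_l(n)}$, where $T_j\in\Gamma$ and the $p_j$ are integer valued polynomials in one or several variables. Walsh \cite{Walsh} proved that for bounded functions $f_j$ and polynomial sequences $g_j$, the averages
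\begin{equation}\label{eq:FBL}
\frac1{N_1\cdots N_d}\sum_{\vec n\in[N_1]\times\cdots\times[N_d]}f_1(g_1(\vec n)x)\cdots f_k(g_k(\vec n)x)
\end{equation}
converge in $L^2(\mu)$. The Furstenberg--Bergelson--Leibman conjecture \cite{BL} asks for almost everywhere convergence. We follow its formulation in \cite{BMSW}, in which $N_1,\ldots,N_d$ tend to infinity independently.

For one function and one variable, the conjecture was proved by Bourgain \cite{Bo89} for $\Gamma=\Z$, by Mirek and Trojan \cite{MT} for abelian groups, by Ionescu, Magyar, Mirek and Szarek \cite{IMMS} in step two, and recently by Song \cite{Song} in every step.

For several functions and arbitrary systems, the known cases include Bourgain's double recurrence theorem \cite{Bo90} and the theorems on polynomials of distinct degrees of Krause, Mirek and Tao \cite{KMT} and of Kosz, Mirek, Peluse, Wan and Wright \cite{KMPWW}. Linear iterates of any length have been treated for distal systems \cite{HSY,DS} and for mixing transformations \cite{OAI}. Averages along cubes with linear iterates were handled by Assani \cite{Assani}, by Chu and Frantzikinakis \cite{CF}, and for commuting transformations by Donoso and Sun \cite{DS}, whose paper is our starting point. In all these results with several functions, each function is moved by an abelian group.

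We prove the conjecture for cubes whose sides are arbitrary polynomial sequences in mutually commuting nilpotent groups.

\begin{thm}\label{THM:cubes}
Let $\Gamma_1,\ldots,\Gamma_d$ be nilpotent groups of invertible measure preserving transformations of $(X,\mu)$ such that the elements of $\Gamma_i$ commute with those of $\Gamma_j$ for $i\ne j$. Let $g_i\colon\Z\to\Gamma_i$ be polynomial sequences and let $f_\e\in L^{p_\e}(\mu)$, $0\neq\e\in\{0,1\}^d$, with $\sum 1/p_\e<1$. Then the average
\[
\frac1{N_1\cdots N_d}\sum_{n_1=1}^{N_1}\cdots\sum_{n_d=1}^{N_d}\ \prod_{\e\ne0}f_\e\bigl(g_1(n_1)^{\e_1}\cdots g_d(n_d)^{\e_d}x\bigr)
\]
converges for $\mu$-a.e. $x\in X$ as $\min N_i\to\infty$.
\end{thm}

The case $g_i(n)=T_i^n$, $N_1=\cdots=N_d$ is the cubic theorem of \cite{DS}, and the case $d=1$ is Song's pointwise theorem on probability spaces. Theorem \ref{THM:cubes} falls short of the full conjecture. In particular, we obtain nothing new about \eqref{eq:FBL} when $d=1$ and $k\geq2$.

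\subsection{Pointwise convergence for arbitrary transformations}
The results of \cite{Assani,CF} show that, with enough variables, no relation is needed between the transformations acting in different functions. Our second theorem is a polynomial result of this type. The polynomials attached to different functions are unrelated too.

\begin{thm}\label{THM:arbitrary}
Let $T_1,\ldots,T_k$ be arbitrary invertible measure preserving transformations of $(X,\mu)$. Let $J_1,\ldots,J_k$ be nonempty subsets of $\{1,\ldots,d\}$ with $J_j\not\subseteq J_{j'}$ for $j\neq j'$. Let $P_j(\vec n)=\sum_{i\in J_j}p_{j,i}(n_i)$, where the $p_{j,i}$ are nonconstant integer valued polynomials. Then for all $f_1,\ldots,f_k\in L^\infty(\mu)$, the average
\[
\frac1{N_1\cdots N_d}\sum_{n_1=1}^{N_1}\cdots\sum_{n_d=1}^{N_d}f_1(T_1^{P_1(\vec n)}x)\cdots f_k(T_k^{P_k(\vec n)}x)
\]
converges for $\mu$-a.e. $x\in X$ as $\min N_i\to\infty$.
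\end{thm}

Behind both theorems is the fact that Host's seminorms (see Section \ref{Sec:Host}) control polynomial averages pointwise, uniformly in all lower order weights.

\begin{thm}\label{THM:seminorm}
Let $g_1,\ldots,g_d$ be as in Theorem \ref{THM:cubes}, with $g_i(0)=\mathrm{id}$. Let $f\in L^\infty(\mu)$ satisfy $\normm{f}_{\Lambda_1,\ldots,\Lambda_d}=0$ whenever each $\Lambda_i$ is a finite index subgroup of the group generated by the values of $g_i$. Then for $\mu$-a.e. $x\in X$,
\[
\sup_{b_1,\ldots,b_d}\Bigl|\frac1{N_1\cdots N_d}\sum_{n_1=1}^{N_1}\cdots\sum_{n_d=1}^{N_d}f\bigl(g_1(n_1)\cdots g_d(n_d)x\bigr)\prod_{i=1}^db_i(\vec n)\Bigr|\longrightarrow0
\]
as $\min N_i\to\infty$, where $b_i$ ranges over all sequences bounded by $1$ that do not depend on $n_i$.
\end{thm}

\subsection{Methods and paper organization}
As in \cite{DS}, the Cauchy--Schwarz inequality bounds our averages by a box average $B_{\vN}(x)$. In each variable, $B_{\vN}$ is the norm of a Hilbert space valued ergodic average. For linear iterates a long average is an average of short ones, so $B_{\vN}$ is dominated by the maximal function of a box average at one fixed scale. For polynomial iterates this fails, because a long average detects residue classes that a short one cannot. The one-function theorem does not repair this, since the Hilbert space changes with $\vN$.

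Our substitute is a Weyl inequality valid on sparse sets (Theorem \ref{Thm:sparse}). The usual Weyl inequality says that a polynomial average is within $S^{-c}$ of a locally periodic function, outside a set of measure $S^{-c}$. We shrink the exceptional set to $S^{-A}$, for any $A$, by multiplying the period by a factor $Q\le S^{O_A(1)}$ that depends on the point. Such a set is small enough for a union bound over all scales and all Hilbert spaces. The dependence of $Q$ on the point costs only a divisor bound. In this way large scales can be replaced by much smaller ones, and iterating brings us down to a fixed scale.

The level inequality behind Theorem \ref{Thm:sparse} is a weak, vector valued form of the arithmetic level-$d$ inequality of Green and Sawhney \cite{GS}. We prove it by the global hypercontractivity method of Keevash, Lifshitz, Long and Minzer \cite{KLLM}. Smoothing along congruence subgroups is taken from \cite{Song}, and the final induction on the faces of the cube follows \cite{Host,DS}.

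Section \ref{Sec:Prelim} fixes notation and states the two results of Song that we use. Section \ref{Sec:Weyl} contains the sparse Weyl inequality and Section \ref{Sec:Box} the estimate for box averages. The three theorems above are proved in Section \ref{Sec:Appl}.

\section{Preliminaries and notation}\label{Sec:Prelim}

\subsection{Actions and kernels}
We write $[N]=\{1,\ldots,N\}$ and $e(t)=e^{2\pi it}$, and $\E$ denotes an average. After passing to a factor, all probability spaces are standard. The functions $f$, $f_\e$, $f_j$ may be assumed real valued. We let groups act on the right, putting $xg=g^{-1}x$ for a transformation $g$. If $\nu$ is a finitely supported function on the group and $v$ is a scalar or vector valued function on $X$, we set
\[
\nu v(x)=\sum_g\nu(g)v(xg),\qquad\text{so that}\qquad \nu(\nu'v)=(\nu*\nu')v .
\]
The same notation is used when the group acts on itself.

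\subsection{The universal polynomial sequence}
We use the group of \cite[Section 1.1]{Song}. Fix $r\geq2$ and $s\geq1$, and let $\mathfrak g$ be the free real $s$-step nilpotent Lie algebra on $X_1,\ldots,X_r$. Let $\Delta=\Delta(s)$ be an integer clearing the denominators of the Baker--Campbell--Hausdorff formula. Let $Y_1,\ldots,Y_m$ be $\Delta$ times an integral Hall basis, with $Y_j=\Delta X_j$ for $j\le r$. We identify $\exp(\sum g_\alpha Y_\alpha)$ with $(g_\alpha)\in\R^m$. The group law then has integer polynomial coefficients and $g^{-1}=-g$. We put
\[
G=G(r,s)=\Z^m,\qquad \gamma(n)=(n,n^2,\ldots,n^r,0,\ldots,0),\qquad H_q=q\Z^m .
\]
Each $H_q$ is a normal subgroup whose cosets are the residue classes modulo $q$. Implied constants may depend on $r$, $s$ and $d$.

Give $Y_j$ the weight $j$ for $j\le r$, and add weights under brackets. The weight $w_\alpha$ of $Y_\alpha$ is at most $D=rs$. The dilations $\delta_tg=(t^{w_\alpha}g_\alpha)$, $t>0$, are automorphisms of the Lie group. Let
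\[
\cB(N,\eta)=\{g\in G\colon |g_\alpha|\le\eta N^{w_\alpha}\text{ for all }\alpha\}.
\]
Products of two elements of $\cB(N,C)$ lie in $\cB(N,O_C(1))$. Moreover, for $g,g'\in\cB(N,C)$, if one of
\begin{equation}\label{eq:three}
g'-g,\qquad g^{-1}g',\qquad g'g^{-1}
\end{equation}
lies in $\cB(N,\eta)$, then all three lie in $\cB(N,O_C(\eta))$. Both facts follow by applying $\delta_{1/N}$ and using the smoothness of the group law on compact sets.

The next lemma shows that the pieces of $\gamma$ along progressions are again images of a universal sequence. A tilde marks objects attached to $\tilde G=G(D,s)$.

\begin{lem}\label{lem:pieces}
For $b,Q\in\N$ there is a homomorphism $\Phi\colon\tilde G\to H_Q$ with $\Phi(\tilde\gamma(t))=\gamma(b+Qt)\gamma(b)^{-1}$. If $b\le N$, then for all $q\in\N$ and $\eta>0$,
\[
H_{Q^Dq}\cap\cB(N,\eta)\subseteq\Phi\bigl(\tilde H_q\cap\tilde{\cB}(N/Q,O(\eta))\bigr).
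\]
\end{lem}

\begin{proof}
The coordinate $\alpha$ of $\gamma(b+h)\gamma(b)^{-1}$ is a homogeneous integer polynomial of degree $w_\alpha$ in $(b,h)$ that vanishes at $h=0$. So this element is $\sum_{j=1}^Dh^jZ_j(b)$ with $Z_j(b)\in\Z^m$. Let $\Phi$ be the Lie homomorphism $\tilde Y_j\mapsto Q^jZ_j(b)$. It sends each $\tilde X_j$ into $Q$ times the Lie ring generated by $X_1,\ldots,X_r$. Hence it sends $\tilde G$ into $H_Q$.

Setting $b=0$ shows that, for $j\le r$, $Z_j(b)$ equals $Y_j$ plus terms of higher weight. Thus the endomorphism $\Theta_b\colon Y_j\mapsto Z_j(b)$ of $\mathfrak g$ is integral and unipotent, and $\Theta_b=\delta_b\Theta_1\delta_b^{-1}$. Its inverse is integral, does not lower weights, and has entries $O(b^{w'-w})$ from weight $w$ to weight $w'$. It therefore maps $\cB(N,\eta)$ into $\cB(N,O(\eta))$. Let $\iota\colon\mathfrak g\to\tilde{\mathfrak g}$ be the natural inclusion, which is integral and preserves weights. Then $\Phi\iota=\Theta_b\delta_Q$, and $\iota\delta_Q^{-1}\Theta_b^{-1}y$ is the required preimage of $y$.
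\end{proof}

\begin{lem}\label{lem:reduction}
Let $g$ be a polynomial sequence of one variable in a nilpotent group, and let $\Gamma(g)$ be the group generated by all $g(n)^{-1}g(n')$. If $r,s$ are large and $q$ is sufficiently divisible, then for every $b\in\Z$ there is a homomorphism $G(r,s)\to\Gamma(g)$, with image of finite index, that sends $\gamma(t)$ to $g(b+qt)^{-1}g(b)$.
\end{lem}

\begin{proof}
Lifting $g$ to a free nilpotent group, we may assume that $\Gamma(g)$ is finitely generated and torsion free. Its rational Lie algebra $\mathfrak n$ contains a lattice $\Lambda$, closed under brackets, with $\exp\Lambda\subseteq\Gamma(g)$. Write $\log(g(b+h)^{-1}g(b))=\sum_{j=1}^rh^jZ_j(b)$, with $Z_j$ polynomial. For $q$ sufficiently divisible, $q^jZ_j(b)/\Delta\in\Lambda$ for all $j$ and $b$. The Lie homomorphism $X_j\mapsto q^jZ_j(b)/\Delta$ then maps $G$ into $\Gamma(g)$. Its image contains $\log(g(n)^{-1}g(b))$ for every $n$, so it is surjective on Lie algebras. Hence the image of $G$ has finite index.
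\end{proof}

\subsection{Two results of Song}
Let $M_N$ be the law of $\gamma(n)$ for $n$ uniform in $[N]$. Fix a smooth $\chi\geq0$ supported in $[-2,2]$ with integral $1$. For real $N\geq1$, let $M^\chi_N$ be the measure giving mass $N^{-1}\chi(n/N)$ to $\gamma(n)$. We write $\check\nu(g)=\nu(g^{-1})$.

\begin{thm}[Song, \cite{Song}]\label{Thm:Song}
\leavevmode
\begin{enumerate}
\item For $1<p\le\infty$ and every measure preserving action of $G$, we have $\|\sup_NM_N|f|\,\|_p\lesssim_p\|f\|_p$, uniformly in the action.
\item There are $k_0\in\N$, $\beta,\beta'>0$, a compactly supported $C^1$ function $\varphi$ on $\R^m$, and $q\Z^m$-periodic functions $a_q$ with $\sum_qq\|a_q\|_\infty<\infty$, such that
\[
\Bigl\|(M_N^\chi*\check M_N^\chi)^{*k_0}-\sum_{q\le N^{\beta}}\varphi_Na_q\Bigr\|_{\ell^1(G)}\lesssim N^{-\beta'},
\]
where $\varphi_N=N^{-\sum w_\alpha}\,\varphi\circ\delta_{1/N}$.
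\end{enumerate}
\end{thm}

Part (1) is \cite[Theorem 1.2(i)]{Song} together with Calder\'on transference. Part (2) is the kernel expansion stated in \cite[Section 1.3]{Song}, with the terms of denominator $q$ collected into $a_q$.

\subsection{Host's measures}\label{Sec:Host}
Let $\Lambda_1,\ldots,\Lambda_d$ be mutually commuting groups acting on $(X,\mu)$. Following \cite{Host}, put $\mu^{[0]}=\mu$. Let $\mu^{[i]}$ be the relatively independent square of $\mu^{[i-1]}$ over the sets invariant under the diagonal action of $\Lambda_i$. Then $\mu^{[d]}$ is a measure on $X^{\{0,1\}^d}$ with marginals $\mu$, and we define
\[
\normm{f}_{\Lambda_1,\ldots,\Lambda_d}^{2^d}=\int\prod_\e f(x_\e)\,d\mu^{[d]} .
\]
The \emph{face action} of $\Lambda_i$ moves the coordinates $x_\e$ with $\e_i=0$ and fixes the others. The face actions commute and preserve $\mu^{[d]}$. The diagonal action of any transformation commuting with all the $\Lambda_i$ also preserves $\mu^{[d]}$.

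\section{A Weyl inequality on sparse sets}\label{Sec:Weyl}

For $q\le N^{1/4}$, let $P_{q,N}$ be the uniform probability measure on $H_q\cap\cB(N,N^{-1/2})$. The goal of this section is the following result.

\begin{thm}\label{Thm:sparse}
There is $c=c(r,s)\in(0,1)$ such that for every $A\geq1$ the following holds for some $C_A$. Let $S\geq C_A$ be a power of two, $W=\mathrm{lcm}(1,\ldots,S)$ and $N\geq e^{S^2}$. Let $G$ act on $(X,\mu)$, let $v$ be a measurable map from $X$ to the unit ball of a finite dimensional Hilbert space $\cH$, and let $F=M_Nv$. Then:
\begin{enumerate}
\item $\int\|F(xy)-F(x)\|\,d\mu(x)\le S^{-c}$ for every $y$ in the support of $P_{W,N}$;
\item for every $x$ outside a set of measure at most $S^{-A}$, there is $Q\le S^{C_A}$ with $\|F(x)-P_{QW,N}F(x)\|\le S^{-c}$.
\end{enumerate}
\end{thm}

It is essential that $c$ does not depend on $A$. We may assume that $\cH$ is complex.

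\subsection{A level inequality}
We say that $h\colon\Z^m\to\cH$ has \emph{level at most $R$} if it is a sum of functions each of which is $t\Z^m$-periodic for some $t\le R$. Such a function cannot concentrate on a set that does not concentrate in a residue class.

\begin{lem}\label{lem:level}
For $k\in\N$ and $\theta>0$ there is $C$ with the following property. Let $R\geq2$ and let $\cT\subseteq\Z^m$ be a box with sides at least $R^C$. Suppose that $E\subseteq\cT$ has relative density at most $\rho$ in $\cT\cap(a+t\Z^m)$ for all $a$ and all $t\le R$. Then every $g$ of level at most $R$ satisfies
\[
\E_{\cT}1_E\|g\|\le CR^\theta\rho^{1-1/2k}\bigl(\E_{\cT}\|g\|^2\bigr)^{1/2}.
\]
\end{lem}

\begin{proof}
We write $\lessapprox$ for an inequality that holds up to a factor $O_{k,\theta'}(R^{\theta'})$ for every $\theta'>0$. Let $\omega(n)$ be the number of prime factors of $n$. If $n\le R^k$, then $(8k)^{\omega(n)}\lessapprox1$. The number of $t\le R$ composed of primes dividing $n$ is also $\lessapprox1$, as it is at most $R^{\theta'}\prod_{p|n}(1-p^{-\theta'})^{-1}$.

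A function $h$ of level at most $R$ is a trigonometric polynomial $h=\sum_{n\le R}h_n$, where $h_n$ collects the frequencies of exact denominator $n$. We view it as a function of independent uniform variables $x_p\in\Z_p^m$, $p$ prime, and write $\|h\|_{2k}$ for its norm on this product space. The function $\|h\|^{2k}$ has frequencies of denominator at most $R^{2k}$, and its coefficients have absolute sum at most $R^{k(m+1)}\|h\|_2^{2k}$. Hence, for large $C$, every box $\cT'$ with sides at least $R^{C-2}$ satisfies
\begin{equation}\label{eq:moments}
\tfrac12\|h\|_{2k}^{2k}\le\E_{\cT'}\|h\|^{2k}\le2\|h\|_{2k}^{2k},
\end{equation}
and the same holds with $k=1$.

For $t\le R$ and $a\in\Z^m$, let $h^{t,a}$ be the function $\sum_{(n,t)=1}h_{tn}$ with the variables $x_p$, $p|t$, frozen at $a$. Put $[h]=\max_{t,a}\|h^{t,a}\|_2$. Note that $[h^{t,a}]\le[h]$.

\smallskip
\noindent\textbf{Claim:} $\|h\|_{2k}\lessapprox[h]$.
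\smallskip

For a fixed vector $u$, a mean zero random vector $Z$ and an independent random sign $\sigma$, convexity gives $\E\|u+Z\|^{2k}\le\E\|u+2\sigma Z\|^{2k}$. The function $h_n$ depends only on the $x_p$ with $p|n$ and has mean zero in each of them. Applying the inequality at every prime, we bound $\|h\|_{2k}$ by the $L^{2k}$ norm of $\sum_n\bigl(\prod_{p|n}2\sigma_p\bigr)h_n$. Now use Bonami's inequality in the signs, which holds for Hilbert space valued functions, and Cauchy--Schwarz among the $n$ with the same prime factors. This gives
\[
\|h\|_{2k}^{2k}\lessapprox\E\Bigl(\sum_n\|h_n\|^2\Bigr)^k=\sum_{n_1,\ldots,n_k}\E\prod_{j=1}^k\|h_{n_j}\|^2 .
\]
Fix $n_1,\ldots,n_{k-1}$ and condition on the $x_p$ with $p|n_1\cdots n_{k-1}$. Write $n_k=tn$, where $t$ is composed of these primes and $n$ is coprime to them. There are $\lessapprox1$ choices of $t$. For each of them, the conditional expectation of $\sum_n\|h_{tn}\|^2$ is at most $[h]^2$, by orthogonality. Repeating this $k$ times proves the claim.

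\smallskip
Let $\pi=1_Eg/\|g\|$, with $\pi=0$ where $g=0$. Put $\hat\pi(\xi)=\E_{x\in\cT}\pi(x)e(-\xi\cdot x)$, and let $h=\sum\hat\pi(\xi)e(\xi\cdot x)$, summed over the $\xi\in(\mathbb Q/\Z)^m$ of denominator at most $R$. By Cauchy--Schwarz on the Fourier coefficients and \eqref{eq:moments},
\[
\E_{\cT}1_E\|g\|=\E_{\cT}\langle\pi,g\rangle\le\|h\|_2\|g\|_2\le2[h]\bigl(\E_{\cT}\|g\|^2\bigr)^{1/2}.
\]
It remains to bound $[h]$. Choose $t,a$ with $\|h^{t,a}\|_2=[h]$. Let $c_t(y)$ be the sum of $e(\zeta\cdot y)$ over the $\zeta$ of exact denominator $t$. By M\"obius inversion, $|c_t(y)|\le\sum_{u|t}u^m1_{y\in u\Z^m}$. Expanding in frequencies, we get
\[
[h]^2=\E_{x\in\cT}\,c_t(a-x)\langle\pi(x),h^{t,a}(x)\rangle\le2\sum_{u|t}\E_{\cT\cap(a+u\Z^m)}1_E\|h^{t,a}\| .
\]
The denominators in $h^{t,a}$ are coprime to $t$, so $x\mapsto h^{t,a}(a+ux)$ has the same $L^{2k}$ norm as $h^{t,a}$. By H\"older's inequality, \eqref{eq:moments} and the claim, the right side is $\lessapprox\rho^{1-1/2k}[h]$. Thus $[h]\lessapprox\rho^{1-1/2k}$.
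\end{proof}

\subsection{Polynomial averages on cells}
We now work on the group. In this subsection $v$ maps $G$ to the unit ball of $\cH$ and $F=M_Nv$. Let $k_0$ be given by Theorem \ref{Thm:Song} for $\tilde G$, and put
\[
c_0=\frac1{2k_0},\qquad c_1=\frac{c_0}8,\qquad R_0=S^{\lceil(A+1)/c_0\rceil}.
\]

Let $\Omega=\prod_\alpha[0,\ell_\alpha)\subseteq G$, where $\ell_\alpha$ is the power of two in $(N^{w_\alpha}/2,N^{w_\alpha}]$. For a power of two $U$, cut $\Omega$ into $U^m$ equal boxes, called \emph{$U$-boxes}. A \emph{$(Q,U)$-cell} is the intersection of a $U$-box with a residue class modulo $Q$. We only use parameters with $U\geq S$ and $Q,U\le S^{O_A(1)}$, and we take $S$ large in terms of $A$. Since $N\geq e^{S^2}$, all $(Q,U)$-cells have the same size up to a factor $1+O(N^{-1/2})$. After rescaling by $Q$, each is a box with sides at least $N^{1/2}$.

Fix a $(Q,U)$-cell $\cC$ and let $U'=U^DR_0$. For $t\le R_0$, the $(Q^Dt,U')$-cells contained in $\cC$ are its \emph{children of order $t$}. For $R\le R_0$, consider the functions that are constant on every child of order $t$, for some $t\le R$. Let $\Pi_R$ be the orthogonal projection of $\ell^2(\cC;\cH)$ onto their span.

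\begin{lem}\label{lem:minor}
There is $F'\colon\cC\to\cH$ with $\sup_{\cC}\|F-F'\|\lesssim1/S$ and
\[
\bigl(\E_{\cC}\|F'-\Pi_RF'\|^2\bigr)^{1/2}\lesssim R^{-c_0}\qquad(1\le R\le R_0).
\]
The implied constants do not depend on $Q$ and $U$.
\end{lem}

\begin{proof}
Let $N'=N/(QU)$ and define
\[
F_b(x)=\frac1{N'}\sum_t\chi(t/N')\,v(x\gamma(b+Qt)),\qquad F'=\E_{b\in[N]}F_b .
\]
The weights given to the integers $n=b+Qt$ differ from the uniform measure on $[N]$ by $O(1/U+1/N')$ in $\ell^1$. This proves the first bound. It suffices to prove the second for each $F_b$.

Let $\Phi$ be as in Lemma \ref{lem:pieces} and $M=\Phi_*\tilde M^\chi_{N'}$. Then $F_b=Mv_b$, where $v_b(x)=v(x\gamma(b))$. By \eqref{eq:three}, $M$ is supported in $H_Q\cap\cB(N,O(1/U))$, and $F_b|_{\cC}$ involves the values of $v_b$ at only $O(|\cC|)$ points. So by duality it is enough to show $\|M^*\phi\|_{\ell^2}\lesssim R^{-c_0}$ for every unit vector $\phi\in\ell^2(\cC;\cH)$ with $\Pi_R\phi=0$. By the spectral theorem and Theorem \ref{Thm:Song},
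\[
\|M^*\phi\|_{\ell^2}^{2k_0}\le\langle(MM^*)^{k_0}\phi,\phi\rangle\le\sum_q|\langle\psi_q,\phi\rangle|+O(N'^{-\beta'}),
\]
where $\psi_q=\bigl(\Phi_*(\varphi_{N'}a_q)\bigr)\phi$. The terms with $q>R$ contribute $O(\sum_{q>R}\|a_q\|_\infty)=O(1/R)$.

Let $q\le R$. If $x,x'$ lie in the same child of order $q$, then $x^{-1}x'$ belongs to $\mathcal Y=H_{Q^Dq}\cap\cB(N,O(1/U'))$. The size of $\mathcal Y$ is comparable to that of a child. By Lemma \ref{lem:pieces}, every $y\in\mathcal Y$ equals $\Phi(\tilde y)$ for some $\tilde y\in\tilde H_q\cap\tilde{\cB}(N/Q,O(1/U'))$. The preimage constructed there has no coordinates of weight above $D$, so $\tilde y\in\tilde{\cB}(N',O(1/R_0))$.

Left multiplication by $\tilde y$ preserves $a_q$ and changes $\varphi_{N'}$ by $O(1/R_0)$ in $\ell^1$. Hence $\|\psi_q(\cdot\,y)-\psi_q\|_{\ell^2}\lesssim\|a_q\|_\infty/R_0$. Let $\bar\psi_q$ be obtained by averaging $\psi_q$ over each child of order $q$. Then
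\[
\|\psi_q-\bar\psi_q\|_{\ell^2(\cC)}^2\lesssim\E_{y\in\mathcal Y}\|\psi_q(\cdot\,y)-\psi_q\|_{\ell^2}^2\lesssim\|a_q\|_\infty^2/R_0^2 .
\]
Since $\bar\psi_q$ is orthogonal to $\phi$, the terms with $q\le R$ contribute $O(1/R_0)$. Therefore $\|M^*\phi\|_{\ell^2}^{2k_0}\lesssim1/R$.
\end{proof}

\begin{lem}\label{lem:global}
Let $E\subseteq\cC$ have relative density $\alpha\geq S^{-A}$, and relative density at most $S^{c_1}\alpha$ in every child of $\cC$. Then every $y\in H_{Q^DW}\cap\cB(N,N^{-1/2})$ satisfies
\[
\E_{x\in E}\|F(xy)-F(x)\|\lesssim_AS^{-c_1}.
\]
\end{lem}

\begin{proof}
Let $E'\subseteq\cC$ be any set of density at most $\rho=2S^{c_1}\alpha$ in every child. Take $k\geq A/c_1$ and $\theta=c_0/2$. Apply Lemma \ref{lem:level} on each child of order one, rescaled by $Q^D$, and then use Cauchy--Schwarz over these children. For $g$ in the range of $\Pi_R$, $2\le R\le R_0$, we obtain
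\[
\E_{\cC}1_{E'}\|g\|\lesssim_AR^{c_0/2}S^{2c_1}\alpha\,\bigl(\E_{\cC}\|g\|^2\bigr)^{1/2}.
\]
Write $F'-\Pi_SF'$ as the sum of $F'-\Pi_{R_0}F'$ and of the terms $(\Pi_{2R}-\Pi_R)F'$, with $R$ dyadic and $S\le R<R_0$. Lemma \ref{lem:minor} gives
\begin{equation}\label{eq:onE}
\E_{\cC}1_{E'}\|F'-\Pi_SF'\|\lesssim_AR_0^{-c_0}+S^{2c_1-c_0/2}\alpha\lesssim S^{-c_1}\alpha .
\end{equation}

Let $E_0$ be the set of $x\in E$ for which $xy$ lies in the same $U'$-box as $x$. By \eqref{eq:three}, the other points of $E$ are within $O(N^{w_\alpha-1/2})$ of the boundary of a $U'$-box in some coordinate. Thus $|E\setminus E_0|\le N^{-1/4}|\cC|\le|E|/S$.

Right multiplication by $y$ fixes the classes modulo $Q^D$ and permutes the classes modulo $Q^Dt$. So $E_0y\subseteq\cC$ has density at most $\rho$ in every child. Moreover $xy\equiv x$ modulo $Q^Dt$ for all $t\le S$, and hence $\Pi_SF'(xy)=\Pi_SF'(x)$ for $x\in E_0$. The lemma follows from \eqref{eq:onE} for $E'=E_0$ and $E'=E_0y$, together with $\|F-F'\|\lesssim1/S$.
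\end{proof}

\subsection{The density increment}

\begin{proof}[Proof of Theorem \ref{Thm:sparse}]
Let $c=c_1/2$. Fix $x_0\in X$ and apply the previous subsection to $g\mapsto v(x_0g)$.

For (1), use Lemma \ref{lem:global} with $E=\cC$ on every $(1,S)$-cell. Then average over the cells and integrate in $x_0$.

For (2), let $E$ be the set of $g\in\Omega$ such that the conclusion fails at $x_0g$. It suffices to show that $E$ has density at most $S^{-A}$ in $\Omega$. If not, its density in some $(1,S)$-cell is at least $S^{-A}$. As long as some child of the current cell raises the density by a factor greater than $S^{c_1}$, pass to that child. This stops after at most $A/c_1$ steps, at a $(Q,U)$-cell $\cC$ with $Q^D,U\le S^{C_A}$ for a suitable $C_A$. Lemma \ref{lem:global} gives
\[
\E_{g\in E\cap\cC}\|F(x_0g)-P_{Q^DW,N}F(x_0g)\|\lesssim_AS^{-c_1}.
\]
For large $S$ this contradicts the definition of $E$.
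\end{proof}

\section{The pointwise estimate for box averages}\label{Sec:Box}

Let $G^d$ act on $(X,\mu)$ and let $|f|\le1$. A superscript $(i)$ on a kernel or a subgroup refers to the $i$-th copy of $G$. For finitely supported probability measures $\nu_1,\ldots,\nu_d$ on $G$, define
\[
B(\nu_1,\ldots,\nu_d)(x)=\Bigl(\E\prod_{\e\in\{0,1\}^d}f\bigl(x(g_{1,\e_1},\ldots,g_{d,\e_d})\bigr)\Bigr)^{1/2},
\]
where the $g_{i,0},g_{i,1}$ are independent with law $\nu_i$. The $d$ actions commute, so for each $i$,
\begin{equation}\label{eq:Hilbert}
B(\nu_1,\ldots,\nu_d)(x)=\|\nu_i^{(i)}v(x)\|_{\cH},\qquad\cH=L^2\Bigl(\prod_{j\ne i}\nu_j\times\nu_j\Bigr).
\end{equation}
Here $v(x)$ is the product of the $2^{d-1}$ translates of $f$ in the other directions. It satisfies $\|v\|\le1$ and does not depend on $\nu_i$. We write $B_{\vN}=B(M_{N_1},\ldots,M_{N_d})$ and $\normm{f}_q=\normm{f}_{H_q^{(1)},\ldots,H_q^{(d)}}$.

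\begin{thm}\label{Thm:box}
We have
\[
\int\limsup_{\min N_i\to\infty}B_{\vN}^2\,d\mu\lesssim\sup_q\normm{f}_q^{2^d}.
\]
\end{thm}

\subsection{Changing the scale}
For $q\le N^{1/4}$, let $K_{q,N}$ be the convolution of $P_{q,N}$ with the law of $\gamma(qn)$, where $n$ is uniform in $[\lfloor N/q\rfloor]$, in this order. Put
\[
\cM_qh=\sup_{N\geq q^4}K_{q,N}|h| .
\]
This operator is bounded on $L^2(\mu)$, uniformly in $q$. Indeed, $\gamma(qn)=\delta_q\gamma(n)$, so Theorem \ref{Thm:Song} (1) applies to the second factor. The supports of the $P_{q,N}$ are symmetric and increase with $N$. By \eqref{eq:three} they have bounded doubling, so the first factor obeys the usual maximal ergodic inequality.

\begin{lem}\label{lem:kernels}
Let $L\le N^{1/4}$, $q,q'\le L^{1/8}$ and $q''=\gcd(q,q')$. Up to errors $O(L^{-1/4})$ in $\ell^1(G)$:
\begin{enumerate}
\item $P_{q,N}*P_{q',L}=P_{q'',N}$;
\item $K_{q,N}*P_{q',L}=K_{q'',N}=K_{q,N}*K_{q',L}$;
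\item $P_{q,N}*M_N=K_{q,N}*M_L$.
\end{enumerate}
Moreover, up to an error $O(N^{-1/4})$:
\begin{enumerate}
\item[(4)] $P_{q,N}*M_N=P_{q,N}*M_N*P_{q,L}$.
\end{enumerate}
\end{lem}

\begin{proof}
Call $g,g'\in\cB(N,O(1))$ \emph{close} if $g\equiv g'$ modulo $q$ and $g-g'\in\cB(N,O(N^{-3/4}))$. In that case, right multiplication by $gg'^{-1}$ preserves $H_q$. By \eqref{eq:three}, it moves only a proportion $O(N^{-1/4})$ of the support of $P_{q,N}$ outside this support. So the right translates of $P_{q,N}$ by close elements differ by $O(N^{-1/4})$ in $\ell^1$. It therefore suffices to couple the random right factors so that they are close. Neither multiplying by an element of $\cB(L,O(1))$ nor changing the argument of $\gamma$ by $O(q)$ affects the size condition. This gives (4) at once.

Let $z$ be uniform in $H_{q''}\cap[0,q)^m$. Splitting $H_{q''}$ into cosets of $H_q$ shows that $P_{q'',N}$ is within $O(N^{-1/4})$ of $P_{q,N}*\mathrm{law}(z)$. If $y$ has law $P_{q',L}$ or $K_{q',L}$, then its class modulo $q$ is uniform on $H_{q''}/H_q$ up to an error $O(qq'L^{-1/2})=O(L^{-1/4})$. Coupling $y$ with $z$ proves (1).

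For (2) we compare $\gamma(qn)y$ with $z\gamma(q''n')$. Couple $n$ and $n'$ so that $|qn-q''n'|\le q$ outside an event of probability $O(q/N)$. Given $n$ and $n'$, both classes modulo $q$ are uniform on $H_{q''}/H_q$ up to $O(L^{-1/4})$, so they can be coupled too.

For (3), couple a uniform $n\in[N]$ with an independent uniform pair $n_0\le N/q$, $n_1\in[L]$. This can be done so that $|n-qn_0|\le q$ and $n\equiv n_1$ modulo $q$, outside an event of probability $O(q/L)$. Then $\gamma(n)$ is close to $\gamma(qn_0)\gamma(n_1)$.
\end{proof}

The next lemma pays for the dependence of $Q$ on the point in Theorem \ref{Thm:sparse}. Recall that $W=\mathrm{lcm}(1,\ldots,S)\le3^S$.

\begin{lem}\label{lem:max}
Let $C,\theta>0$, let $S$ be large in terms of $C$ and $\theta$, and put
\[
\cU h=\sup_{N\geq e^{S^3}}\ \max_{Q\le S^C}K_{QW,N}h .
\]
Then $\|\cU h\|_2\le S^\theta\|h\|_2+e^{-S}$ whenever $0\le h\le1$.
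\end{lem}

\begin{proof}
Let $L=\lceil e^{S^2}\rceil$. Let $\mathfrak m$ be the M\"obius function and $\tau$ the divisor function. For $t\le S^C$ put
\[
E_t=\sum_{u|t}\mathfrak m(t/u)P_{uW,L},
\]
and define $E_t'$ in the same way at the scale $\lfloor L^{1/4}\rfloor$. These operators are self-adjoint and have norm at most $\tau(t)$. We write $\approx$ for equality of kernels up to $e^{-3S}$ in $\ell^1$.

By Lemma \ref{lem:kernels} (1) and M\"obius inversion, $E_tE'_t\approx E_t$, and $E_tE'_{t'}\approx0$ for $t\ne t'$. Taking adjoints in the first relation, we get $E_tE_{t'}\approx E_tE'_{t'}E_{t'}\approx0$ for $t\ne t'$. Schur's test for the operator matrix $(E_tE_{t'})$ gives
\[
\sum_{t\le S^C}\|E_th\|_2^2\le2\max_{t\le S^C}\tau(t)^2\,\|h\|_2^2 .
\]
By Lemma \ref{lem:kernels} (2), $K_{tW,N}E_t\approx\sum_{u|t}\mathfrak m(t/u)K_{uW,N}$. Summing over $t|Q$ gives $K_{QW,N}\approx\sum_{t|Q}K_{tW,N}E_t$. Hence
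\[
\cU h\le\max_{Q\le S^C}\tau(Q)^{1/2}\Bigl(\sum_{t\le S^C}(\cM_{tW}E_th)^2\Bigr)^{1/2}+e^{-S}.
\]
The uniform boundedness of the $\cM_q$ and the divisor bound finish the proof.
\end{proof}

\subsection{One reduction step}
Let $\mathcal N=\{\lceil e^{\sqrt k}\rceil\colon k\in\N\}$. Consecutive elements of $\mathcal N$ have ratio tending to $1$. By \eqref{eq:Hilbert}, it is thus enough to prove Theorem \ref{Thm:box} for $\vN\in\mathcal N^d$. At most $t^2$ elements of $\mathcal N$ have logarithm at most $t$.

Let $c$ be as in Theorem \ref{Thm:sparse}. Fix an integer $\lambda\geq12d/c$ and put
\[
S_j=2^{\lambda^j},\qquad W_j=\mathrm{lcm}(1,\ldots,S_j),\qquad L_j=\lceil e^{S_j^2}\rceil\in\mathcal N .
\]
We say that $N$ lies in \emph{band $j$} if $S_{j-1}^3<\log N\le S_j^3$. In particular $L_j$ lies in band $j$.

A vector $\vN\in\mathcal N^d$ is \emph{$j$-admissible} if no coordinate lies in band $j$ and no coordinate lies above band $j+d$. In that case let $I$ be the set of $i$ with $N_i$ above band $j$. The \emph{reduction} $\vN^*$ is obtained by replacing $N_i$ with $L_j$ for all $i\in I$.

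\begin{prop}\label{Prop:step}
For every large $j$ there is a function $0\le e_j\le1$ with $\|e_j\|_2\lesssim S_j^{-c/8}$ such that, for all $j$-admissible $\vN$,
\[
B_{\vN}\le\Bigl(\prod_{i\in I}K^{(i)}_{W_j,N_i}\Bigr)B_{\vN^*}+e_j .
\]
\end{prop}

\begin{proof}
Write $S,W,L$ for $S_j,W_j,L_j$. At most $S^{6d\lambda^d}$ vectors in $\mathcal N^d$ have no coordinate above band $j+d$. For each of them, and each direction $i$ with $N_i$ above band $j$, apply Theorem \ref{Thm:sparse} (2) to \eqref{eq:Hilbert} with $A=6d\lambda^d+2$. The union $X_0$ of the exceptional sets has measure at most $1/S$.

Put $V_ih=\max_{Q\le S^{C_A}}K^{(i)}_{QW,N_i}h$. Off $X_0$, Lemma \ref{lem:kernels} (3) shows that for some $Q\le S^{C_A}$,
\[
\|M_{N_i}v(x)\|\le\|P_{QW,N_i}M_{N_i}v(x)\|+S^{-c}\le\bigl(K_{QW,N_i}\|M_Lv\|\bigr)(x)+2S^{-c}.
\]
Thus $B_{\vN}\le V_iB_{\vN'}+2S^{-c}+1_{X_0}$, where $\vN'$ has $L$ in place of $N_i$. The operators $V_i$ are monotone and subadditive, and they preserve constants. Applying the inequality successively to the elements $i_1<\cdots<i_k$ of $I$, we get
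\begin{equation}\label{eq:chain}
B_{\vN}\le V_{i_1}\cdots V_{i_k}B_{\vN^*}+2dS^{-c}+\sum_{l=0}^{k-1}V_{i_1}\cdots V_{i_l}1_{X_0}.
\end{equation}

We now remove the maxima over $Q$. This is where the empty band is used. Each coordinate of $\vN^*$ either equals $L$ or has logarithm at most $S^{3/\lambda}$. So there are only $O(S^{6d/\lambda})=O(S^{c/2})$ possible reductions, and each determines $I$. Let
\[
P^I=\prod_{i\in I}P^{(i)}_{W,L},\qquad h=\max_{\vN^*}|B_{\vN^*}-P^IB_{\vN^*}| .
\]
Each function in the maximum is bounded by $1$, and by Theorem \ref{Thm:sparse} (1) it has integral at most $dS^{-c}$. Hence $\|h\|_2\lesssim S^{-c/4}$.

By Lemma \ref{lem:kernels} (2), $V_iP^{(i)}_{W,L}g\le K^{(i)}_{W,N_i}g+e^{-S}$ for $0\le g\le1$. Kernels in different directions commute. So we may use this for $i=i_k,\ldots,i_1$ in turn and obtain
\[
V_{i_1}\cdots V_{i_k}B_{\vN^*}\le\Bigl(\prod_{i\in I}K^{(i)}_{W,N_i}\Bigr)B_{\vN^*}+de^{-S}+V_{i_1}\cdots V_{i_k}h .
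\]
Together with \eqref{eq:chain}, this proves the required inequality with $e_j$ the minimum of $1$ and
\[
3dS^{-c}+\sum_{l=0}^d\ \sum_{i_1<\cdots<i_l}\bigl(\cU^{(i_1)}\cdots\cU^{(i_l)}1_{X_0}+\cU^{(i_1)}\cdots\cU^{(i_l)}h\bigr),
\]
where $\cU$ is defined with $C=C_A$. The bound on $\|e_j\|_2$ follows from Lemma \ref{lem:max} with $\theta=c/(8d)$.
\end{proof}

\subsection{Iteration}

\begin{proof}[Proof of Theorem \ref{Thm:box}]
Fix a large $j_0$, and let all coordinates of $\vN\in\mathcal N^d$ lie above band $j_0$. Let $j_1$ be the highest empty band below the highest occupied one. Then $j_1\geq j_0$ and $\vN$ is $j_1$-admissible. If $j_1>j_0$, all coordinates of $\vN^*$ are still above band $j_0$, and we repeat the procedure with $\vN^*$. This produces bands $j_1>\cdots>j_l=j_0$ with $j_a\le j_{a+1}+d$, and sets $I_1\subseteq\cdots\subseteq I_l=[d]$. The final vector is $\vec L_{j_0}=(L_{j_0},\ldots,L_{j_0})$. Let $K_a$ be the kernel given by Proposition \ref{Prop:step} at step $a$. Then
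\[
B_{\vN}\le K_1\cdots K_lB_{\vec L_{j_0}}+\sum_{a=0}^{l-1}K_1\cdots K_ae_{j_{a+1}} .
\]

These compositions collapse to single kernels, so maximal constants do not accumulate. Indeed, suppose that direction $i$ is first reduced at step $a_0$. Its factor in $K_1\cdots K_a$ is
\[
K_{W_{j_{a_0}},N_i}*K_{W_{j_{a_0+1}},L_{j_{a_0}}}*\cdots*K_{W_{j_a},L_{j_{a-1}}}.
\]
Apply Lemma \ref{lem:kernels} (2) from left to right. It shows that this kernel equals $K_{W_{j_a},N_i}$ up to $O(\sum_{j>j_a}L_j^{-1/4})=O(e^{-S_{j_a}})$ in $\ell^1$.

Let $\cM^jh$ be the maximum of $\cM^{(i_1)}_{W_j}\cdots\cM^{(i_k)}_{W_j}h$ over all $i_1<\cdots<i_k$. We have shown that, for all $\vN$ under consideration,
\[
B_{\vN}\le\cM^{j_0}B_{\vec L_{j_0}}+\sum_{j\geq j_0}\Bigl(e_j+\sum_{j'=j+1}^{j+d}\cM^{j'}e_j+O(e^{-S_j})\Bigr).
\]
The right side does not depend on $\vN$. Taking $L^2$ norms and letting $j_0\to\infty$, we conclude that
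\begin{equation}\label{eq:Doob}
\Bigl\|\limsup_{\min N_i\to\infty}B_{\vN}\Bigr\|_2\lesssim\limsup_{N\to\infty}\|B_{(N,\ldots,N)}\|_2 .
\end{equation}

It remains to estimate the right side of \eqref{eq:Doob}. Fix a large power of two $S$, let $W=\mathrm{lcm}(1,\ldots,S)$, and fix $L\geq W^8$. By Theorem \ref{Thm:sparse} (1) and Lemma \ref{lem:kernels} (4), for all large $N$ and all $v$ with $\|v\|\le1$,
\[
\|M_Nv\|_{L^2(\mu)}\le\|P_{W,L}v\|_{L^2(\mu)}+O(S^{-c/2}).
\]
We apply this to \eqref{eq:Hilbert} in one direction after another. For any fixed large $L'_1,\ldots,L'_d$ we get
\[
\limsup_{N\to\infty}\|B_{(N,\ldots,N)}\|_2\le\|B(P_{W,L'_1},\ldots,P_{W,L'_d})\|_2+O(S^{-c/2}).
\]
The supports of the $P_{W,L}$ form a F\o lner sequence in $H_W$. Let $L'_1,\ldots,L'_d\to\infty$ in this order. By the mean ergodic theorem, the square of the norm on the right tends to $\normm{f}_W^{2^d}$. Letting $S\to\infty$ finishes the proof.
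\end{proof}

\section{Applications to pointwise convergence}\label{Sec:Appl}

Let $G^d$ act on $X$. For $J\subseteq[d]$, let $\gamma_J(\vec n)\in G^d$ have $i$-th entry $\gamma(n_i)$ for $i\in J$, and trivial entries otherwise. Suppose that $J\neq\emptyset$, and that for each $i\in J$ the sequence $b_i$ is bounded by $1$ and does not depend on $n_i$. Then $|J|$ applications of the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:CS}
\Bigl|\E_{\vec n\in\prod[N_i]}f(x\gamma_J(\vec n))\prod_{i\in J}b_i(\vec n)\Bigr|^{2^{|J|}}\le B^J_{\vN}(x)^2,
\end{equation}
where $B^J_{\vN}$ is the box average of $f$ in the directions of $J$.

\subsection{Cubic averages}

\begin{proof}[Proof of Theorem \ref{THM:cubes}]
Split each $n_i$ into residue classes $b_i+qt_i$, with $q$ as in Lemma \ref{lem:reduction}, and absorb the transformations $g_i(b_i)$ into the functions. We are reduced to an action of $G^d$ and to the averages
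\begin{equation}\label{eq:faces}
\E_{\vec n\in\prod[N_i]}\prod_{J\in\mathcal E}f_J(x\gamma_J(\vec n)),
\end{equation}
where $\mathcal E$ is a family of subsets of $[d]$ closed under taking subsets. By H\"older's inequality and Theorem \ref{Thm:Song} (1), iterated over the directions, almost everywhere convergence passes to limits in the spaces $L^{p_\e}$. So we may assume that all functions are bounded. For the same reason, we may approximate any one of them in $L^2$.

We argue by induction on $|\mathcal E|$, for all $r,s$ and all actions at once. The case $\mathcal E=\{\emptyset\}$ is trivial. Otherwise let $J$ be a maximal element of $\mathcal E$. Call a function \emph{basic} if it has the form
\[
\E\Bigl(\prod_{i\in J}h_i\Bigm|X\Bigr),
\]
where $\pi\colon Y\to X$ is an extension of $H_q^d$-systems for some $q$, and $h_i\in L^\infty(Y)$ is $H_q^{(i)}$-invariant. A product of basic functions is basic: pass to a common $q$ and take the relatively independent joining of the two extensions over $X$. Hence the basic functions span a dense subspace of $L^2(\mathcal Z)$ for some $\sigma$-algebra $\mathcal Z$. It suffices to treat the following two cases.

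\smallskip
\noindent\textbf{Case 1: $\E(f_J|\mathcal Z)=0$.} Fix $q$. Let $Y=X^{\{0,1\}^J}$, equipped with Host's measure for the groups $H_q^{(i)}$, $i\in J$. Let these groups act by the face actions, and let the groups $H_q^{(i)}$, $i\notin J$, act diagonally. The coordinate $x_0$ is a factor map onto $X$. For $\e\ne0$, the function $f_J(x_\e)$ is invariant under $H_q^{(i)}$ whenever $\e_i=1$. Thus $\E(\prod_{\e\ne0}f_J(x_\e)|X)$ is basic, and so it is orthogonal to $f_J$.

This says that the seminorm of $f_J$ along the $H_q^{(i)}$, $i\in J$, vanishes. As $q$ is arbitrary, Theorem \ref{Thm:box} gives $B^J_{\vN}\to0$ a.e. Every other member of $\mathcal E$ omits an element of $J$. By \eqref{eq:CS}, the average \eqref{eq:faces} tends to $0$ a.e.

\smallskip
\noindent\textbf{Case 2: $f_J$ is basic}, with data $q,Y,\pi,h_i$. It is enough to prove convergence on each class $\vec n=\vec b+q\vec t$. By Lemma \ref{lem:pieces}, $\gamma(b_i+qt_i)=\Phi_i(\tilde\gamma(t_i))\gamma(b_i)$ for homomorphisms $\Phi_i\colon\tilde G\to H_q$. We absorb the factors $\gamma(b_i)$ into the functions. This replaces $f_J(x)$ by $f_J(xa)$, where $a=\gamma_J(\vec b)$. The new function is basic with the same $q$ and $h_i$: use the factor map $y\mapsto\pi(y)a^{-1}$, and let $u\in H_q^d$ act on $Y$ as $a^{-1}ua$.

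Through the $\Phi_i$, the group $\tilde G^d$ acts on $Y$. Our average is the conditional expectation on $X$ of an average of the form \eqref{eq:faces} on $Y$, with $\prod_{i\in J}h_i$ at the face $J$. By invariance,
\[
h_i(y\tilde\gamma_J(\vec t\,))=h_i(y\tilde\gamma_{J\setminus\{i\}}(\vec t\,)).
\]
So $h_i$ can be merged with the function at the face $J\setminus\{i\}$. The average on $Y$ then involves only $\mathcal E\setminus\{J\}$, and it converges a.e. by the induction hypothesis. Dominated convergence for conditional expectations gives convergence a.e. on $X$.
\end{proof}

\subsection{Averages for arbitrary transformations}

\begin{proof}[Proof of Theorem \ref{THM:seminorm}]
Split the variables into residue classes and apply Lemma \ref{lem:reduction}. Since $g_i(0)=\mathrm{id}$, the group $\Gamma(g_i)$ is generated by the values of $g_i$. The image of every $H_q$ has finite index in it. Composing $f$ with $\prod g_i(b_i)$ only conjugates the subgroups in the hypothesis. So the resulting function satisfies $\normm{\cdot}_q=0$ for all $q$, and the result follows from Theorem \ref{Thm:box} and \eqref{eq:CS}.
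\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:arbitrary}]
We may assume $p_{j,i}(0)=0$. Let $\mathcal Z_j$ be the Host--Kra factor of order $d$ of $(X,\mu,T_j)$ \cite{HK}. If $\E(f_j|\mathcal Z_j)=0$, then the Host seminorm of $f_j$ along any at most $d$ nonzero powers of $T_j$ vanishes. This follows from the standard monotonicity and scaling properties of these seminorms (see \cite{FK}).

For $j'\ne j$, the polynomial $P_{j'}$ omits a variable of $J_j$. Fix the variables outside $J_j$ and apply Theorem \ref{THM:seminorm} to the sequences $T_j^{p_{j,i}(n)}$, $i\in J_j$. We find that the average tends to $0$ a.e. when $\E(f_j|\mathcal Z_j)=0$. Hence we may assume that every $f_j$ is $\mathcal Z_j$-measurable.

By \cite[Proposition 3.1]{CFH}, $f_j$ is then an $L^2$ limit of uniformly bounded functions $f'$ such that $(f'(T_j^nx))_n$ is a nilsequence for a.e. $x$. Bourgain's maximal inequality \cite{Bo89}, iterated over the variables in $J_j$, allows us to replace $f_j$ by such a function. For a.e. $x$ we are now averaging a product of nilsequences evaluated at the polynomials $P_j(\vec n)$. These averages converge along all F\o lner sequences in $\Z^d$ by Leibman's theorem \cite{Leib}.
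\end{proof}

\begin{thebibliography}{99}

\bibitem{Assani} I. Assani, Pointwise convergence of ergodic averages along cubes, \emph{J. Anal. Math.} 110 (2010).

\bibitem{BL} V. Bergelson and A. Leibman, A nilpotent Roth theorem, \emph{Invent. Math.} 147 (2002).

\bibitem{Bo89} J. Bourgain, Pointwise ergodic theorems for arithmetic sets, \emph{Publ. Math. IH\'ES} 69 (1989).

\bibitem{Bo90} J. Bourgain, Double recurrence and almost sure convergence, \emph{J. Reine Angew. Math.} 404 (1990).

\bibitem{BMSW} J. Bourgain, M. Mirek, E. M. Stein and J. Wright, On a multi-parameter variant of the Bellow--Furstenberg problem, \emph{Forum Math. Pi} 11 (2023).

\bibitem{CF} Q. Chu and N. Frantzikinakis, Pointwise convergence for cubic and polynomial multiple ergodic averages of non-commuting transformations, \emph{Ergodic Theory Dynam. Systems} 32 (2012).

\bibitem{CFH} Q. Chu, N. Frantzikinakis and B. Host, Ergodic averages of commuting transformations with distinct degree polynomial iterates, \emph{Proc. Lond. Math. Soc.} 102 (2011).

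\bibitem{DS} S. Donoso and W. Sun, Pointwise convergence of some multiple ergodic averages, \emph{Adv. Math.} 330 (2018); arXiv:1609.02529.

\bibitem{FK} N. Frantzikinakis and B. Kuca, Joint ergodicity for commuting transformations and applications to multiple recurrence, \emph{Invent. Math.} 239 (2025).

\bibitem{GS} B. Green and M. Sawhney, New bounds for the Furstenberg--S\'ark\"ozy theorem, arXiv:2411.17448.

\bibitem{Host} B. Host, Ergodic seminorms for commuting transformations and applications, \emph{Studia Math.} 195 (2009).

\bibitem{HK} B. Host and B. Kra, Nonconventional ergodic averages and nilmanifolds, \emph{Ann. of Math.} 161 (2005).

\bibitem{HSY} W. Huang, S. Shao and X. Ye, Pointwise convergence of multiple ergodic averages and strictly ergodic models, \emph{J. Anal. Math.} 139 (2019).

\bibitem{IMMS} A. D. Ionescu, \'A. Magyar, M. Mirek and T. Z. Szarek, Polynomial averages and pointwise ergodic theorems on nilpotent groups, \emph{Invent. Math.} 231 (2023).

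\bibitem{KLLM} P. Keevash, N. Lifshitz, E. Long and D. Minzer, Hypercontractivity for global functions and sharp thresholds, \emph{J. Amer. Math. Soc.} 37 (2024).

\bibitem{KMPWW} D. Kosz, M. Mirek, S. Peluse, R. Wan and J. Wright, The multilinear circle method and a question of Bergelson, arXiv:2411.09478.

\bibitem{KMT} B. Krause, M. Mirek and T. Tao, Pointwise ergodic theorems for non-conventional bilinear polynomial averages, \emph{Ann. of Math.} 195 (2022).

\bibitem{Leib} A. Leibman, Pointwise convergence of ergodic averages for polynomial actions of $\Z^d$ by translations on a nilmanifold, \emph{Ergodic Theory Dynam. Systems} 25 (2005).

\bibitem{MT} M. Mirek and B. Trojan, Discrete maximal functions in higher dimensions and applications to ergodic theory, \emph{Amer. J. Math.} 138 (2016).

\bibitem{OAI} OpenAI, Pointwise multiple ergodic averages for mixing transformations, preprint (2026), github.com/openai/math.

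\bibitem{Song} H. Song, Pointwise ergodic theorems on nilpotent groups of arbitrary step, arXiv:2612.34171.

\bibitem{Walsh} M. Walsh, Norm convergence of nilpotent ergodic averages, \emph{Ann. of Math.} 175 (2012).

\end{thebibliography}

\end{document}
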